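\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\gs}{\operatorname{guess}}
\newcommand{\tow}{\operatorname{tower}}

\begin{document}
\title{Exponential Lower Bounds for Testing Graphic Matroid Freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bhattacharyya, Chen, Sudan and Xie showed that freeness from a fixed graphic matroid is a testable property of Boolean functions. Their test rejects a function that is $\eps$-far from the property with probability at least an inverse tower function of $1/\eps$, and they left open whether a weak bound is ever necessary. For cycles the truth has since been found to be polynomial, and to our knowledge polynomial bounds had not been ruled out for any matroid.

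We show that for every $a>0$ there is a graphic matroid for which the rejection probability can be as small as $2^{-\eps^{-a}}$, and for which non-adaptive one-sided testers need $2^{\Omega(\eps^{-a})}$ queries. The same construction gives a fixed graph whose removal lemma requires $\delta\le 2^{-\eps^{-a}}$. The previous lower bounds for the graph removal lemma, which come from Behrend's construction, are quasi-polynomial.
\end{abstract}

\section{Introduction}

A tester for a property of functions reads its input at a few points. It should accept if the input has the property, and reject with noticeable probability if the input is \emph{$\eps$-far} from it, meaning that at least an $\eps$ fraction of the values must be changed to obtain the property. Once a property is known to be testable, one wants to know how this probability depends on $\eps$. When the analysis goes through a regularity lemma, the resulting dependence is of tower type, and it is seldom known how much of this loss is real. This paper shows that for a basic family of linear-invariant properties an exponential loss is unavoidable.

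\paragraph{The properties, and our results:}
Let $G$ be a connected simple graph with $k$ edges. A \emph{placement} of $G$ in $\F^n$ is a map $v\mapsto x_v$ from $V(G)$ to $\F^n$. The tuples $(x_u+x_v)_{uv\in E(G)}$ are exactly the images of the graphic matroid of $G$ under linear maps, and a uniform placement corresponds to a uniform linear map. So the properties studied by Bhattacharyya, Chen, Sudan and Xie~\cite{BCSX} can be defined as follows.

\begin{defn}
A function $f:\F^n\to\{0,1\}$ \emph{contains $G$ at $x$} if $f(x_u+x_v)=1$ for every edge $uv$. It is \emph{$G$-free} if it contains $G$ at no placement. We write $t_G(f)$ for the fraction of placements at which $f$ contains $G$, and $\tau_G(\eps)$ for the infimum of $t_G(f)$ over all $n$ and all $f$ that are $\eps$-far from being $G$-free.
\end{defn}

Thus $\tau_G(\eps)$ is the worst-case rejection probability of the natural $k$-query test. The main theorem of~\cite{BCSX}, extending work of Green~\cite{Green}, gives $\tau_G(\eps)\ge 1/\tow(\mathrm{poly}(1/\eps))$, where $\tow(h)$ is a tower of twos of height $h$. Its authors leave open whether any of these properties needs so weak a bound.

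Fox's proof of the graph removal lemma~\cite{Fox}, combined with a reduction of Kr\'al', Serra and Vena~\cite{KSV1}, lowers the height of the tower to $O(\log(1/\eps))$. For cycles much more is true. Fox and Lov\'asz~\cite{FL} proved that $\tau_{K_3}(\eps)$ is polynomial, with optimal exponent $13.239\ldots$, and Fox, Lov\'asz and Sauermann~\cite{FLS} proved a polynomial bound for every cycle. The hardness results that we know of~\cite{BX,FK,HX,FL} are all polynomial as well. Our main theorem shows that cycles are not representative. Call a tester \emph{one-sided} if it always accepts $G$-free functions.

\begin{theorem}\label{thm:main1}
For every $a>0$ there is a graph $G$, with $k$ edges say, such that the following hold for all sufficiently small $\eps>0$.
\begin{enumerate}
\item $\tau_G(\eps)\le 2^{-\eps^{-a}}$.
\item For all large $n$, every one-sided $q$-query tester for $G$-freeness on $\F^n$ rejects some $\eps$-far function with probability at most $4\cdot 2^q q^k\cdot 2^{-\eps^{-a}}$. If the tester is non-adaptive, the factor $2^q$ can be omitted.
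\end{enumerate}
\end{theorem}

So no choice of $k$-query tester in the theorem of~\cite{BCSX} can avoid an exponentially small rejection probability. Also, non-adaptive one-sided testers that reject with probability $2/3$ need $2^{\Omega(\eps^{-a})}$ queries. The graph $G$ is explicit: it is the join of six odd cycles.

Our second theorem concerns the graph removal lemma. This lemma says that a graph on $m$ vertices with at most $\delta m^{|V(G)|}$ copies of $G$ can be made $G$-free by deleting $\eps m^2$ edges, for some $\delta=\delta_G(\eps)>0$. Using Behrend's progression-free sets~\cite{Behrend}, Ruzsa and Szemer\'edi~\cite{RS} showed that $\delta\le\eps^{\Omega(\log(1/\eps))}$ for triangles, and Alon~\cite{Alon} did so for all non-bipartite graphs. To our knowledge nothing beyond a quasi-polynomial bound was known for any fixed $G$; see the survey~\cite{CF}.

\begin{theorem}\label{thm:main2}
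Let $a$, $G$ and $\eps$ be as in Theorem~\ref{thm:main1}. For arbitrarily large $m$ there is a graph on $m$ vertices that has at most $2^{-\eps^{-a}}m^{|V(G)|}$ copies of $G$, and from which at least $\eps m^2$ edges must be deleted to destroy them all.
\end{theorem}

These bounds do not match Fox's tower. We return to the gap in Section~\ref{sec:conc}.

\paragraph{Techniques:}
Think of each edge $uv$ as a checker that sees only $x_u+x_v$. We want very few placements to pass all checks, even though each checker sees a nearly uniform string when a passing placement is suitably sampled.

The basic step is simple. Suppose that a checker requires its string to be balanced, and that the other checkers have already pinned down the zeros of this string. Then the ones are pinned down too. This costs the checker almost nothing, provided it does not know in advance which coordinates are the zeros. Moreover, once a coordinate is pinned on a connected spanning subgraph, it is pinned on every edge. Edge-disjoint spanning subgraphs can therefore take turns, and pin $n$ coordinates starting from $O(1)$.

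To do this the checkers need $O(n)$ bits of instructions, which must be consistent with one another. We write the instructions in coordinates that have been pinned earlier. One set of instructions can be used by many vertices at once, each working on different coordinates. As a result, instructions for length $n$ suffice to deliver instructions for length $wn$, where $w$ grows with the graph. Each such round costs only a constant factor in $\eps$.

\paragraph{Significance of problems/results:}
Behrend's construction rests on convexity over the integers, and the polynomial bounds of~\cite{FL,FLS} show that it has no analogue for cycles in $\F^n$. Our construction is a different source of hard instances, which exploits the density of the pattern. It shows that systems of complexity one over $\F$, the class isolated in~\cite{BCSX}, do not in general have polynomial or even quasi-polynomial removal lemmas.

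\paragraph{Related works:}
Testability for arbitrary binary matroids is due to Shapira~\cite{Shapira} and to Kr\'al', Serra and Vena~\cite{KSV2}. Tower-type lower bounds are known for regularity lemmas~\cite{Gowers,Green}, but they do not transfer to removal. An exponential lower bound was recently obtained for induced removal in ordered binary matrices~\cite{OpenAI}. It relies on the order, and on edits that create new copies.

Hamming weight constraints are used to restrict the solutions of linear equations in~\cite{CW,KSS}. The way in which rigidity spreads through overlapping sets of uncertainty resembles Rubinstein's electronic mail game~\cite{Rubinstein}. Section~\ref{sec:final} uses established ideas: labels and homomorphisms as in~\cite{Alon,BCSX}, a random linear change of variables as in~\cite{BX}, and the passage to graphs from~\cite{KSV1}.

\paragraph{Organization of this paper:}
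Section~\ref{sec:defs} states the three lemmas on which the proof rests. They are proved in Sections~\ref{sec:ladders}, \ref{sec:keys} and~\ref{sec:rounds}. Section~\ref{sec:final} deduces the two theorems, and Section~\ref{sec:conc} lists what remains open.

\section{Additional definitions, results, and overview of proofs}\label{sec:defs}

Logarithms are binary, $|x|$ denotes Hamming weight, and all implied constants are absolute.

\subsection{Systems with one set for each edge}

It is convenient to let every edge have its own set of allowed values.

\begin{defn}
An \emph{$H$-system} in $\F^N$ assigns a set $\Omega_e\subseteq\F^N$ to each edge $e$ of a graph $H$. A placement is \emph{valid} if $x_u+x_v\in\Omega_{uv}$ for all edges $uv$. The system is \emph{$K$-spread} if some distribution on valid placements satisfies $\Pr[x_u+x_v=z]\le 2^{K-N}$ for every edge $uv$ and every $z$.
\end{defn}

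Many deletions are needed to destroy the valid placements of a spread system. Both theorems therefore come from the next lemma.

\begin{lem}\label{lem:system}
There is an absolute constant $C\ge1$ such that for every integer $w\ge2$ there is a complete $6$-partite graph $H_w$, with equal parts, having the following property. For every $T\ge1$ there is a $CT$-spread $H_w$-system in which at most a $2^{-w^T}$ fraction of the placements are valid.
\end{lem}

\subsection{Overview of proofs}

For random variables $X,Y$ with finite ranges, let
\[
\gs(X\mid Y)=\sum_y\max_x\Pr[X=x,\,Y=y].
\]
This is the best probability of guessing $X$ from $Y$. It does not increase when $Y$ is replaced by a function of $Y$, and conditioning on an event of probability at least $1/2$ at most doubles it.

Our first object formalizes the idea of checkers taking turns.

\begin{defn}
A \emph{ladder} on $\F^n$ consists of a pair $(D_\gamma,r_\gamma)$, with $r_\gamma\in D_\gamma\subseteq\F^n$, for each of several \emph{colors} $\gamma$. We require that there be subspaces $\F^n=Z_0\supseteq\dots\supseteq Z_s=\{0\}$ and colors $\gamma_1,\dots,\gamma_s$ such that, for every $j$,
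\begin{equation}\label{eq:step}
z\in Z_{j-1}\ \text{ and }\ r_{\gamma_j}+z\in D_{\gamma_j}\quad\Longrightarrow\quad z\in Z_j .
\end{equation}
A random ladder has \emph{size} $\ell$ if it takes at most $2^\ell$ values. It has \emph{cost} $\kappa$ if $\gs(r_\gamma\mid D_\gamma)\le2^{\kappa-n}$ for every color $\gamma$.
\end{defn}

\begin{lem}\label{lem:ladder}
For every $n\ge1$ there is a random ladder on $\F^n$ with $9$ colors, size $O(n)$ and cost $O(1)$.
\end{lem}

We next distribute the colors over the edges of $K_{18,18}$. This gives a \emph{key}: a secret string $g$ determines a system with a unique solution up to translation, and the edge $(i,j)$ receives a short message $\sigma_{ij}(g)$ describing its own constraint. The message and the value of the solution on that edge are jointly almost uniform.

\begin{lem}\label{lem:key}
There are positive integers $b,c,\kappa$ such that for every $n\ge1$ there are maps
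\[
y_i:\F^{cn}\to\F^n,\qquad \sigma_{ij}:\F^{cn}\to\F^{bn},\qquad S_{ij}:\F^{bn}\to\{\text{subsets of }\F^n\}\qquad(i,j\in\Z_{18})
\]
with the following properties.
\begin{enumerate}
\item[(a)] For every $g$, vectors $\xi_i,\eta_j\in\F^n$ satisfy $\xi_i+\eta_j\in S_{ij}(\sigma_{ij}(g))$ for all $i,j$ if and only if the $36$ vectors $\xi_i+y_i(g)$ and $\eta_j$ are all equal.
\item[(b)] For uniform $g$ and all $i,j,s,y$, we have $\Pr[\sigma_{ij}(g)=s,\ y_i(g)=y]\le2^{\kappa-bn-n}$.
\end{enumerate}
\end{lem}

Finally, to prove Lemma~\ref{lem:system}, we use keys of length $w^{t-1}$ to generate and deliver keys of length $w^t$, for $t=1,\dots,T$.

\section{Short ladders of constant cost exist}\label{sec:ladders}

In this section we prove Lemma~\ref{lem:ladder}. We first build a ladder of quadratic size, and then compress it. Both steps use the Gilbert--Varshamov bound, which follows by taking a random subspace.

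\begin{fact}\label{fact:gv}
If $\sum_{i\le t}\binom mi\le2^{m-d}$, then $\F^m$ has a $d$-dimensional subspace in which every nonzero vector has weight greater than $t$.
\end{fact}

\subsection{A ladder of quadratic size}

Let $Q_m$ be the set of $x\in\F^m$ whose weight is within $m/1000$ of $m/2$. By Hoeffding's inequality, its density is at least $1-2\exp(-2m/10^6)$.

\begin{claim}\label{clm:isolate}
If $x\in Q_m$ and $d\le0.4m$, there is a $d$-dimensional subspace $U$ with $(x+U)\cap Q_m=\{x\}$.
\end{claim}

\begin{proof}
We have $|x|-d\ge0.099m$ and $\sum_{i\le m/500}\binom mi\le2^{0.03m}$. By Fact~\ref{fact:gv}, applied to the support of $x$, there is a $d$-dimensional subspace $U$ whose nonzero vectors are supported inside the support of $x$ and have weight greater than $m/500$. For any such vector $u$, we have $|x+u|=|x|-|u|<m/2-m/1000$.
\end{proof}

\begin{claim}\label{clm:generic}
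For every $n$ there is a random ladder on $\F^n$ with $3$ colors, size $O(n^2)$ and cost $O(1)$.
\end{claim}

\begin{proof}
Partition $[n]$ into sets $I_1,\dots,I_s$, with $|I_j|=j$ for $j<s$ and $1\le|I_s|\le s$. Define the \emph{window} $W_j=I_{j-2}\cup I_{j-1}\cup I_j$, where $I_0=I_{-1}=\emptyset$, and give it the color $j\bmod3$. Windows of the same color are disjoint. For $j\ge6$ we have $|W_j|\ge j$ and $|I_j|\le0.4|W_j|$.

Let $Q^j\subseteq\F^{W_j}$ be $Q_{|W_j|}$ if $j\ge10^6$, and $\{0\}$ otherwise. The product of the densities of all the $Q^j$ is at least a positive absolute constant. Regard $\F^{I_j}$ as a coordinate subspace of $\F^{W_j}$. For each $x\in Q^j$, fix an invertible linear map $B_{j,x}$ of $\F^{W_j}$ such that
\begin{equation}\label{eq:isolate}
\bigl(x+B_{j,x}\F^{I_j}\bigr)\cap Q^j=\{x\}.
\end{equation}
Claim~\ref{clm:isolate} provides such a map for $j\ge10^6$, and the identity works otherwise.

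For a color $\gamma$, let $R_\gamma$ be the set of vectors in $\F^n$ whose restriction to each window $W_j$ of color $\gamma$ lies in $Q^j$. Then $|R_\gamma|=\Omega(2^n)$. Choose $u_\gamma\in R_\gamma$ for each $\gamma$, and $M\in\mathrm{GL}_n(\F)$, uniformly and independently. Let $B_\gamma$ be the block-diagonal map that acts as $B_{j,x}$ on each window $W_j$ of color $\gamma$, where $x=u_\gamma|_{W_j}$, and as the identity on the other coordinates. Put
\[
M_\gamma=B_\gamma M,\qquad D_\gamma=M_\gamma^{-1}R_\gamma,\qquad r_\gamma=M_\gamma^{-1}u_\gamma .
\]
The size is at most $n^2+3n$. For each value of $u_\gamma$ the matrix $M_\gamma$ is uniform, so the two are independent. Hence
\[
\gs(r_\gamma\mid D_\gamma)\le\gs(r_\gamma\mid M_\gamma)=1/|R_\gamma|=O(2^{-n}).
\]

To verify~\eqref{eq:step}, let $Z_j$ consist of the $z$ for which $Mz$ vanishes on $I_1\cup\dots\cup I_j$. Let $\gamma$ be the color of $W_j$, and let $x=u_\gamma|_{W_j}$. Suppose that $z\in Z_{j-1}$ and $r_\gamma+z\in D_\gamma$. Then $z'=(Mz)|_{W_j}$ lies in $\F^{I_j}$, and $x+B_{j,x}z'\in Q^j$. By~\eqref{eq:isolate}, $z'=0$, so $z\in Z_j$.
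\end{proof}

\subsection{Compressing a ladder}

We now replace the random matrix by a random partition of the coordinates, which has a much shorter description. Weight checks then determine a vector only up to about $\sqrt n$ errors. A ladder on a smaller space removes these errors.

\begin{claim}\label{clm:compress}
Let $n$ be sufficiently large and let $m=\lceil n^{2/3}\rceil$. Suppose that $\F^m$ has a random ladder with $p\le6$ colors, size $\ell$ and cost $\kappa\ge1$. Then $\F^n$ has one with $p+3$ colors, size $\ell+O(n)$ and cost $\kappa$.
\end{claim}

\begin{proof}
Let $F_1=F_2=1,F_3=2,\dots$ be the Fibonacci numbers, let $s$ be least with $F_s\ge n$, and put $p_j=F_j/(F_1+\dots+F_s)$. Then
\[
s=O(\log n),\qquad np_1=np_2\le1,\qquad \sum_j(s-j+1)p_j=O(1).
\]
Form a random partition $I_1,\dots,I_s$ of $[n]$ by putting each coordinate in $I_j$ with probability $p_j$, independently. Put $t=\lceil\sqrt{2n}\,\rceil$.

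\emph{The three new colors.} For $3\le j\le s$, give the window $W_j=I_{j-2}\cup I_{j-1}\cup I_j$ the color $j\bmod3$. On each window $W_j$ of color $\gamma$, let $r_\gamma$ be the indicator of $I_j$. Fill its other coordinates with independent uniform bits. Let $D_\gamma$ be the set of vectors with weight at least $np_j-t$ on each window $W_j$ of color $\gamma$.

Since $p_j=p_{j-1}+p_{j-2}$, the vector $r_\gamma$ is exactly uniform given the windows of color $\gamma$. These windows determine $D_\gamma$, so $\gs(r_\gamma\mid D_\gamma)=2^{-n}$. By Chebyshev's inequality, the event
\[
\bigl||I_j|-np_j\bigr|\le t\quad\text{for all }j
\]
has probability at least $1-\sum_jnp_j/t^2\ge1/2$. From now on we condition on this event. Then $r_\gamma\in D_\gamma$ and $\gs(r_\gamma\mid D_\gamma)\le2^{1-n}$.

\emph{The old colors.} By Fact~\ref{fact:gv}, fix a subspace $\mathcal C\subseteq\F^n$ of codimension $O(t\log n)$ with no nonzero vector of weight at most $2t$. Write $z_I$ for $z$ with its coordinates outside $I$ set to zero. The subspace
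\[
Z=\{z: z_{I_j}\in\mathcal C\text{ for all }j\}
\]
has codimension $O(\sqrt n\log^2n)\le m$. As a function of the partition, choose a surjective linear map $\phi:\F^n\to\F^m$ with $\ker\phi\subseteq Z$.

Sample the given ladder $(D'_\gamma,r'_\gamma)$ on $\F^m$, independently of everything so far. For each of its colors, let $D_\gamma=\phi^{-1}(D'_\gamma)$, and let $r_\gamma$ be a uniform element of $\phi^{-1}(r'_\gamma)$. Then
\[
\gs(r_\gamma\mid D_\gamma)\le\gs(r_\gamma\mid\phi,D'_\gamma)=2^{m-n}\gs(r'_\gamma\mid D'_\gamma)\le2^{\kappa-n}.
\]

\emph{The chain.} Pulling back the chain of the given ladder yields a chain from $\F^n$ down to $\ker\phi$ that satisfies~\eqref{eq:step}. We continue it with
\[
Y_j=\{z\in\ker\phi: z\text{ vanishes on }I_1\cup\dots\cup I_j\}\qquad(2\le j\le s).
\]
Since $|I_1|,|I_2|\le t+1\le2t$, we have $Y_2=\ker\phi$. Clearly $Y_s=\{0\}$. Let $j\ge3$ and let $\gamma$ be the color of $W_j$. Suppose that $z\in Y_{j-1}$ and $r_\gamma+z\in D_\gamma$. The weight of $r_\gamma+z$ on $W_j$ is $|I_j|-|z_{I_j}|$, so
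\[
|z_{I_j}|\le|I_j|-np_j+t\le2t.
\]
As $z_{I_j}\in\mathcal C$, it is zero, and $z\in Y_j$.

\emph{The size.} The new ladder is determined by the given ladder, the at most nine vectors $r_\gamma$, and the partition. Encode the partition by writing $s-j+1$ in unary for each coordinate in turn, where $I_j$ is its part. This takes $\sum_j(s-j+1)|I_j|\le O(n)+s^2t=O(n)$ bits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
For bounded $n$, take $D_\gamma=\{0\}$ and $r_\gamma=0$, which has cost $n$. For large $n$, let $m=\lceil n^{2/3}\rceil$ and $m'=\lceil m^{2/3}\rceil$. Claim~\ref{clm:generic} gives a ladder on $\F^{m'}$ of size $O(n^{8/9})$. Now apply Claim~\ref{clm:compress} twice.
\end{proof}

\section{Ladders yield keys}\label{sec:keys}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Sample a ladder from Lemma~\ref{lem:ladder}, with colors $0,\dots,8$ and cost $\kappa_0=O(1)$. Give the edge $(i,j)\in\Z_{18}^2$ of $K_{18,18}$ the color $\gamma$ for which $i-j\in\{2\gamma,2\gamma+1\}$. Each color class is a Hamilton cycle. Choose independent uniform vectors $y_i\in\F^n$. For an edge $(i,j)$ of color $\gamma$, put
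\[
J_{ij}=(D_\gamma,\ y_i+r_\gamma).
\]
This pair determines the set $S(J_{ij})=D_\gamma+y_i+r_\gamma$.

\emph{The solution is unique.} We check that, for every outcome, the sets $S(J_{ij})$ satisfy the equivalence in (a). Put $z_{ij}=\xi_i+y_i+\eta_j$. The condition $\xi_i+\eta_j\in S(J_{ij})$ says that $r_\gamma+z_{ij}\in D_\gamma$. It certainly holds if $z_{ij}=0$.

Conversely, assume it for all $i,j$, and suppose that all $z_{ij}$ lie in $Z_{l-1}$. By~\eqref{eq:step}, $z_{ij}\in Z_l$ on the edges of color $\gamma_l$. These edges form a connected spanning subgraph, so the $36$ vectors $\xi_i+y_i$ and $\eta_j$ are congruent modulo $Z_l$. Thus all $z_{ij}$ lie in $Z_l$. By induction on $l$, they all vanish.

\emph{Encoding the messages.} The vector $y_i+r_\gamma$ is uniform and independent of the ladder. Hence
\[
\gs(y_i\mid J_{ij})=\gs(r_\gamma\mid D_\gamma)\le2^{\kappa_0-n}.
\]
Choose an absolute constant $b$ such that each $J_{ij}$ takes at most $2^{bn-1}$ values. Fix $i,j$. For each such value $J$, let
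\[
p(J)=2^{n-\kappa_0}\max_y\Pr[J_{ij}=J,\ y_i=y],
\]
so that $\sum_Jp(J)\le1$. We can therefore assign to the values $J$ disjoint subsets of $\F^{bn}$ of sizes $\lceil p(J)2^{bn-1}\rceil$. Put $S_{ij}(s)=S(J)$ if $s$ is assigned to $J$, and $S_{ij}(s)=\emptyset$ if $s$ is unassigned. Let $\sigma_{ij}$ be a uniformly random string among those assigned to $J_{ij}$. If $s$ is assigned to $J$, then
\[
\Pr[\sigma_{ij}=s,\ y_i=y]\le\frac{2^{\kappa_0-n}p(J)}{p(J)2^{bn-1}}=2^{\kappa_0+1-bn-n}.
\]

\emph{Encoding the randomness.} The tuple of all $y_i$ and $\sigma_{ij}$ takes at most $2^{cn}$ values, where $c=18+18^2b$. Give a value of probability $p$ the capacity $\lfloor2p\cdot2^{cn}\rfloor$. The capacities sum to at least $2^{cn}$, so we can map every $g\in\F^{cn}$ to a value without exceeding any capacity. This defines $y_i(g)$ and $\sigma_{ij}(g)$. Only values of positive probability are used, so (a) holds for every $g$. For uniform $g$, each value has at most twice its original probability, so (b) holds with $\kappa=\lceil\kappa_0\rceil+2$.
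\end{proof}

\section{Short keys deliver longer keys}\label{sec:rounds}

In this section we prove Lemma~\ref{lem:system}. Let $b,c,\kappa$ be as in Lemma~\ref{lem:key}. Fix $w$ and $T$, and put $n_t=w^t$.

\subsection{The construction}

\paragraph{The graph.}
Let $L=120(c+36b)w$. The graph $H_w$ is complete $6$-partite, and we call its parts \emph{teams}. Each team has one vertex for every pair consisting of a \emph{type} in $\Z_{18}$ and an \emph{index} in $[L]$. For a team $X$, let $X_j$ be the set of its vertices of type $j$.

A \emph{position} is an ordered triple $\pi=(A,P,R)$ of distinct teams, so there are $120$ positions. An edge \emph{uses} $\pi$ if it joins $A$ to $P\cup R$. For each position, fix an ordering $(B,B',B'')$ of the other three teams. In every round, a new key will be delivered to the edges that use $\pi$. Its secret will be known to the edges between $A$ and $B$.

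\paragraph{The coordinates.}
The coordinates of $\F^N$ are divided into rounds $t=1,\dots,T$. For each position $\pi=(A,P,R)$, round $t$ contains
\begin{itemize}
\item a \emph{secret field} of $cn_t$ coordinates, and
\item for each $X\in\{P,R\}$ and $j\in\Z_{18}$, a \emph{message field} $(X,j)$ of $bn_t$ coordinates.
\end{itemize}
Cut every field of round $t$ into \emph{cells} of $n_{t-1}$ coordinates. Each round then has exactly $L$ cells, which we number $1,\dots,L$. When a string as long as a field is used within a cell, we mean its restriction to that cell.

\paragraph{The locks.}
A \emph{lock} in cell number $l$ is specified by a position $\pi'$ and a set of \emph{leaves}, which lie in the last two teams of $\pi'$. Its \emph{pins} are the $18$ vertices of index $l$ in the first team of $\pi'$. The \emph{edges of the lock} are those joining a pin to a leaf, and they all use $\pi'$. Each cell in a field of $\pi=(A,P,R)$ receives locks as follows.
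\begin{center}
\begin{tabular}{lll}
cell & position $\pi'$ & leaves\\ \hline
secret field, first lock & $(B',A,B)$ & $A$\\
secret field, second lock & $(B'',B,A)$ & $B$\\
message field $(X,j)$ & $(B,A,X)$ & $A\cup X_j$
\end{tabular}
\end{center}
The leaves of every lock include all types. The two locks in a cell of a secret field have no vertex in common.

\paragraph{The random placement.}
Choose independent uniform \emph{secrets} $g^{t,\pi}\in\F^{cn_t}$ for $1\le t\le T$ and all $\pi$, and put $g^{0,\pi}=0$. Let $y_i^{t,\pi}$ and $\sigma_{ij}^{t,\pi}$ be the values at $g^{t,\pi}$ of the maps of Lemma~\ref{lem:key}, with $n=n_t$.

Consider a cell of round $t$ in a field of $\pi$. The \emph{offset} $o_v$ of a leaf $v$ is $\sigma_{ij}^{t,\pi}$ if the field is the message field $(X,j)$ and $v\in A_i$. All other offsets are zero. We place the vertices in this cell by three rules.
\begin{enumerate}
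\item In a lock with position $\pi'$, put the pin of type $i$ at $y_i^{t-1,\pi'}$, and put each leaf $v$ at $o_v$.
\item In a secret field, then add $g^{t,\pi}$ to all pins and leaves of the second lock.
\item Put every vertex that belongs to no lock of the cell at an independent uniform point.
\end{enumerate}

\paragraph{The checks.}
Call $x_u+x_v$ the \emph{view} of the edge $uv$. From its view an edge makes the following \emph{readings}, for each $\pi=(A,P,R)$ and $t\ge1$.
\begin{itemize}
\item An edge between $A$ and $B$ reads its view in the secret field of $\pi$ in round $t$ as $g^{t,\pi}$.
\item An edge between $A_i$ and $X_j$, where $X\in\{P,R\}$, reads its view in the message field $(X,j)$ of $\pi$ in round $t$ as $\sigma_{ij}^{t,\pi}$.
\end{itemize}
The messages $\sigma_{ij}^{0,\pi}$ are constants, and we regard them as always read correctly.

Now let $e$ be an edge of a lock with position $\pi'$, in a cell of round $t$ in a field of $\pi$. Suppose that $e$ joins the pin of type $i$ to a leaf $v$ of type $j$. Since $e$ uses $\pi'$, it has a reading $\hat s$ of $\sigma_{ij}^{t-1,\pi'}$. It also has a value $\hat o_v$ for the offset. Indeed, either $o_v$ is zero by definition, or $e$ joins $B$ to $A$ and computes $o_v$ from its reading of $g^{t,\pi}$. The edge checks that
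\begin{equation}\label{eq:check}
(\text{its view in the cell})+\hat o_v\in S_{ij}(\hat s),
\end{equation}
where $S_{ij}$ is the map of Lemma~\ref{lem:key} for $n=n_{t-1}$. Let $\Omega_e$ be the set of views that pass all the checks of $e$.

In the random placement all readings are correct, and the left side of~\eqref{eq:check} is $y_i^{t-1,\pi'}$. By Lemma~\ref{lem:key}(a), the random placement is always valid.

\subsection{Valid placements are rare}

\begin{claim}\label{clm:sound}
For every round and every $\pi=(A,P,R)$, a valid placement is constant on $A$ in the secret field of $\pi$.
\end{claim}

\begin{proof}
Fix a valid placement $x$. We prove the claim by induction on $t$, together with the following statement: there are strings $g^{t,\pi}$ such that every reading of a message of round $t$ equals the corresponding $\sigma_{ij}(g^{t,\pi})$. This statement holds for $t=0$. Assume it for $t-1$.

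Consider a lock of round $t$ in which, for each leaf $v$, all edges of the lock at $v$ compute the same value $\hat o_v$. Choose one leaf of each type. Let $\xi_i$ be the location in the cell of the pin of type $i$, and let $\eta_j=x_v+\hat o_v$ for the chosen leaf $v$ of type $j$. By the induction hypothesis and~\eqref{eq:check}, Lemma~\ref{lem:key}(a) applies. It gives $\eta_j=\xi_0+y_0(g^{t-1,\pi'})$ for all $j$. Any leaf can be among those chosen, so $x_v+\hat o_v$ is the same for all leaves of the lock.

In the secret field of $\pi$ all offsets are zero. Hence $x$ is constant there on $A$, and also on $B$. All edges between $A$ and $B$ therefore make the same reading, which we take as $g^{t,\pi}$.

It follows that in the message field $(X,j)$ all edges of the locks compute the offsets determined by this $g^{t,\pi}$. So for $u\in A_i$ and $v\in X_j$ we have, in this field,
\[
x_u+x_v=\hat o_u+\hat o_v=\sigma_{ij}(g^{t,\pi}).
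\]
This completes the induction.
\end{proof}

\subsection{Every view is nearly uniform}

\begin{claim}\label{clm:spread}
In the random placement, the view of any edge takes any given value with probability at most $2^{120(\kappa T+1)-N}$.
\end{claim}

\begin{proof}
Fix an edge $e$. Consider a cell of round $t$ in a field of $\pi=(A,P,R)$. Since no edge lies inside a team, the cell is of exactly one of four kinds.
\begin{description}
\item[Free:] An endpoint of $e$ belongs to no lock of the cell. The views in such cells are uniform, and independent of each other and of all secrets.
\item[Cross:] The cell is in the secret field, and the endpoints belong to different locks. The view is $g^{t,\pi}$, restricted to the cell, plus a function of the secrets of round $t-1$. Neither endpoint is in $P\cup R$, so $e$ does not use $\pi$.
\item[Message:] The cell is in a message field $(X,j)$, and $e$ joins some $A_i$ to $X_j$. Then $e$ uses $\pi$. All cells of this field are of this kind, and together they show $\sigma_{ij}^{t,\pi}$.
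\item[Lock:] $e$ is an edge of a lock with position $\pi'$. Then $e$ uses $\pi'$, and the view is $y_i^{t-1,\pi'}+o_v$, where $i$ is the type of the pin and $v$ is the leaf.
\end{description}
In a lock cell, $o_v$ is either zero or a function of the view of $e$ in the secret field of $\pi$, and in the latter case that field consists of cross cells. So adding $\hat o_v$ in every lock cell is a bijection on views. We may therefore assume that each lock cell shows $y_i^{t-1,\pi'}$.

Charge cross cells and message cells to the pair $(t,\pi)$, and lock cells to $(t-1,\pi')$. At most one lock cell is charged to any pair. Indeed, the pin must be the endpoint of $e$ in the first team of $\pi'$, and its index identifies the cell.

Fix a target view. For $t\ge1$, let $E_{t,\pi}$ be the event that the cells charged to $(t,\pi)$ agree with the target, and let $d$ be their total number of coordinates. This event depends only on $g^{t,\pi}$ and the secrets of earlier rounds. Condition on the latter.

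If $e$ does not use $\pi$, only cross cells are charged to $(t,\pi)$. They show shifts of disjoint parts of $g^{t,\pi}$, so $E_{t,\pi}$ has probability $2^{-d}$. If $e$ uses $\pi$, no cross cells are charged. The charged cells then show $\sigma_{ij}^{t,\pi}$ and possibly $y_i^{t,\pi}$, where $i$ and $j$ are the types of the endpoints of $e$. By Lemma~\ref{lem:key}(b), summed over $y$ if necessary, $E_{t,\pi}$ has probability at most $2^{\kappa-d}$.

Given the earlier rounds, the events of round $t$ are independent. We multiply these bounds over all rounds and positions, and include the free cells. This accounts for all coordinates except those charged to round $0$. There are at most $120$ of these, since $n_0=1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:system}]
The graph $H_w$ does not depend on $T$. By Claim~\ref{clm:spread}, the system is $CT$-spread with $C=120(\kappa+1)$, which does not depend on $w$. By Claim~\ref{clm:sound}, in every valid placement two fixed vertices agree on a fixed secret field of round $T$. This field has $cn_T\ge w^T$ coordinates, so at most a $2^{-w^T}$ fraction of placements are valid.
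\end{proof}

\section{Freeness can be exponentially hard to test}\label{sec:final}

It remains to merge the sets $\Omega_e$ into a single function. We first enlarge $H_w$ so that its edges cannot trade roles, except by an automorphism.

Given $a$, choose $w\ge\max(2,2^{2aC})$, and let $h$ be the size of a team. Let $G$ be the \emph{join} of six cycles of length $2h+1$, that is, their disjoint union together with all edges between different cycles. Identify each team with $h$ pairwise non-adjacent vertices of its own cycle. Then $H_w$ is an induced subgraph of $G$. Write $V=V(G)$ and $\nu=|V|$, and let $\mathbf e_v$ $(v\in V)$ be the standard basis of $\F^V$.

\begin{claim}\label{clm:core}
Every homomorphism from $G$ to itself is an automorphism. Moreover, suppose that $\alpha:V\to\F^V$ is such that, for every edge $uv$, the sum $\alpha_u+\alpha_v$ equals $\mathbf e_{u'}+\mathbf e_{v'}$ for some edge $u'v'$. Then there are a vector $z$ and an automorphism $\psi$ with $\alpha_v=z+\mathbf e_{\psi(v)}$ for all $v$.
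\end{claim}

\begin{proof}
The graph $G$ has chromatic number $18$, and deleting any vertex lowers it. So a homomorphism from $G$ to itself is onto, and hence is an automorphism.

Choose one vertex from each cycle. Their six images under $\alpha$ are pairwise at Hamming distance $2$. After translating one image to $0$, the other five become distinct, pairwise intersecting $2$-element sets, and so have a common element. Thus the six images are all at distance $1$ from some vector $z$, which is the coordinatewise majority of any three of them. Consequently $z$ does not change when one chosen vertex is replaced, and it is the same for all choices. So $\alpha_v=z+\mathbf e_{\psi(v)}$ for some map $\psi:V\to V$. The hypothesis says that $\psi$ is a homomorphism.
\end{proof}

Given a small $\eps$, let $T$ be the largest integer with $\eps\le2^{-CT-2\nu}$. Then $T\ge1$ and
\[
w^T\ge2^{2aCT}\ge\bigl(2^{-C-2\nu}/\eps\bigr)^{2a}\ge\eps^{-a}.
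\]
Put $\delta=2^{-\eps^{-a}}$. Extend the system of Lemma~\ref{lem:system} to $G$ by setting $\Omega_e=\F^N$ for the new edges, and place the new vertices independently and uniformly. Every new edge has a new endpoint, so its view is uniform. We obtain a $CT$-spread $G$-system in which at most a $\delta$ fraction of placements are valid. Both properties persist if we increase $N$ by adding unconstrained coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Define $f:\F^V\times\F^N\to\{0,1\}$ by letting $f(\alpha,z)=1$ exactly when $\alpha=\mathbf e_u+\mathbf e_v$ and $z\in\Omega_{uv}$ for some edge $uv$.

Suppose that $f$ contains $G$ at $v\mapsto(\alpha_v,x_v)$. By Claim~\ref{clm:core}, $\alpha$ determines an automorphism $\psi$, and then $v\mapsto x_{\psi^{-1}(v)}$ is valid. For each fixed $\alpha$ this happens for at most a $\delta$ fraction of the $x$. Hence $t_G(f)\le\delta$.

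Let $f'$ be $G$-free, and sample a valid $x$ from the spread distribution. The function $f$ contains $G$ at $v\mapsto(\mathbf e_v,x_v)$ and $f'$ does not. So they differ at one of the points $(\mathbf e_u+\mathbf e_v,\,x_u+x_v)$ with $uv\in E(G)$. Any given point occurs among these with probability at most $2^{CT-N}$. Thus $f$ and $f'$ differ in at least $2^{N-CT}$ points, which is a fraction $2^{-CT-\nu}\ge\eps$ of the domain. This proves part~1.

For part~2, let $n\ge\nu+N$, and let $\Phi:\F^n\to\F^V\times\F^N$ be a uniformly random linear map. It is onto with probability at least $1/4$. In that case $f\circ\Phi$ is, after a change of basis, $f$ with unconstrained coordinates added. So it is $\eps$-far from being $G$-free, by the argument just given.

For any fixed placement $x$ in $\F^n$, the function $f\circ\Phi$ contains $G$ at $x$ with probability at most $\delta$. Indeed, if the points $x_v$ are affinely independent, then $\Phi\circ x$ is uniform up to translation, and the probability is $t_G(f)$. Otherwise the probability is zero, since by Claim~\ref{clm:core} the function $f$ contains $G$ only at affinely independent placements.

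A one-sided tester can reject only if its input contains $G$ at a placement all of whose edge sums were queried. Otherwise, the function that equals $1$ only on the queried ones would be $G$-free and would give the same answers. Fix the tester's coins. There are then at most $2^q$ possible query sets, and only one if the tester is non-adaptive. Each query set contains the edge sums of at most $q^k$ placements, up to translation. So the tester rejects $f\circ\Phi$ with probability at most $2^qq^k\delta$ on average over $\Phi$, or $q^k\delta$ in the non-adaptive case. For some surjective $\Phi$, the rejection probability is at most four times this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\Gamma$ have vertex set $V\times\F^N$, with $(u,x)$ adjacent to $(v,x')$ when $uv\in E(G)$ and $x+x'\in\Omega_{uv}$. It has $m=\nu2^N$ vertices, and $N$ can be arbitrarily large.

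If $v\mapsto(\psi(v),x_v)$ is a homomorphism from $G$ to $\Gamma$, then $\psi$ is an automorphism by Claim~\ref{clm:core}, and $v\mapsto x_{\psi^{-1}(v)}$ is valid. So $\Gamma$ has at most $\delta m^\nu$ copies of $G$.

Now sample $x$ from the spread distribution, and an independent uniform $z\in\F^N$. Then $v\mapsto(v,x_v+z)$ is a copy of $G$, and it contains any given edge of $\Gamma$ with probability at most $2^{CT-2N}$. Destroying all these copies takes at least $2^{2N-CT}=2^{-CT}\nu^{-2}m^2\ge\eps m^2$ deletions.
\end{proof}

\section{Conclusions and future work}\label{sec:conc}

Together with Fox's bound, Theorem~\ref{thm:main1} shows that for the graphs constructed here, and all small $\eps$,
\[
2^{\eps^{-a}}\ \le\ 1/\tau_G(\eps)\ \le\ \tow\bigl(O_G(\log(1/\eps))\bigr).
\]
The statement one would most like is that the upper bound is tight for some $G$. We have neither proved nor disproved it. Each of our rounds costs a constant factor in $\eps$ and multiplies the dimension by $w$. A tower would require rounds that exponentiate the dimension at the same cost.

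Our graphs are very large, and the proof of Claim~\ref{clm:spread} needs the teams to be independent sets. It would be interesting to treat cliques, and to determine which graphs have polynomial $\tau_G$. In particular, Theorem~\ref{thm:main2} says nothing about the triangle removal lemma for graphs.

Finally, for adaptive one-sided testers that reject with constant probability, Theorem~\ref{thm:main1} gives only $\Omega(\eps^{-a})$ queries, and we have no bound for two-sided testers. We do not know whether either kind needs exponentially many queries.

\end{document}
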